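\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\fold}{\operatorname{fold}}

\begin{document}

\title{Scaling limit of the random walk on visible lattice points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A point of $\Z^2$ is visible if its coordinates are coprime. We determine the diffusive scaling limit of the simple random walk on the infinite nearest-neighbor component of visible points, started from any fixed vertex. The limit is a non-degenerate Brownian motion reflected inside one of eight octants, the octant being chosen uniformly at random. We also prove a Quenched Invariance Principle for the random coprime colouring, which is the local limit of the visible points. There the limit is the unreflected Brownian motion with the same variance. The proofs adapt Biskup's de-randomized homogenization to an environment with missing edges. Moment conditions on conductances are replaced by a family of paths built from sieve estimates and primes in short intervals.
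\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Main question and outlook}
Let $V$ denote the set of $x=(x_1,x_2)\in\Z^2$ with $\gcd(x_1,x_2)=1$. These are the lattice points visible from the origin. Connect two of them when they are nearest neighbors in $\Z^2$, and let $\CC$ be the component of $(1,1)$. This component contains the row $x_2=1$, and Vardi~\cite{V} proved that it has a positive asymptotic density. Let $X$ be the simple random walk on $\CC$, interpolated linearly between integer times. Our goal is to find the limit law in $C([0,\infty),\R^2)$ of
\begin{equation}\label{E:scaled}
B^{(n)}_t:=\frac1n X_{n^2t},\qquad t\ge0.
\end{equation}

This is the problem of the ant in a labyrinth, posed for a labyrinth that contains no randomness. Stochastic homogenization does not address it, since $V$ is a single non-periodic configuration. Biskup~\cite{B} has developed a homogenization theory for individual configurations of positive conductances. Subject to moment bounds, he shows that convergence of block averages to an ergodic law forces a Brownian limit, whose covariance is computed from that law.

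We carry his method over to $\CC$. Here block averages give the correct variance but the wrong process. Write $\Lambda_r:=[-r,r]^2\cap\Z^2$. The only visible points on the two axes and the two diagonals are the eight points of
\[
O:=\Lambda_1\smallsetminus\{0\}.
\]
A nearest-neighbor path cannot jump over any of these four lines, so the walk can pass from one octant to another only through $O$. The lines have zero density and block averages do not see them. Much of the work below goes into showing that arithmetic creates no other obstruction of this kind.

\subsection{The stochastic counterpart}
Let $\Omega:=\widehat\Z^2$, where $\widehat\Z$ is the group of profinite integers, and let $\PP$ be the Haar probability measure on $\Omega$. The shifts $\tau_x(\omega):=\omega+x$ with $x\in\Z^2$ act ergodically because $\Z^2$ is dense in $\Omega$. The \emph{random coprime colouring} is the set
\[
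V(\omega):=\bigl\{x\in\Z^2\colon \omega+x\not\equiv(0,0)\bmod p\text{ for every prime }p\bigr\}.
\]
Thus $V=V(0)$. For $\PP$-a.e.\ $\omega$, the set $V(\omega)$ has a unique infinite component $\CC(\omega)$; see \cite{M,LLM} or Proposition~\ref{P:avg} below.

Call $\varphi\colon\Omega\to\R$ \emph{periodic} if it depends only on $\omega$ modulo some integer. Let $\deg(x)$ be the degree of $x$ in the infinite component, set to zero when $x$ is not in it, and put
\begin{equation}\label{E:a}
\theta:=\E\deg(0),\qquad
a:=\inf_{\varphi\text{ periodic}}\E\sum_{i=1,2}1_{\{0,e_i\in\CC(\omega)\}}\bigl(\delta_{i1}+\varphi\circ\tau_{e_i}-\varphi\bigr)^2 .
\end{equation}
Finally, let $\sigma^2:=2a/\theta$.

\subsection{Main results}
Let $W:=\{x\in\R^2\colon 0<x_2<x_1\}$ and let $\GG$ be the group of the eight symmetries of the square. The map $\fold(x):=(\max_i|x_i|,\min_i|x_i|)$ sends $x$ to the point of its $\GG$-orbit in $\overline W$. If $B$ is a standard planar Brownian motion, then $\fold(B)$ is the Brownian motion in $\overline W$ with normal reflection at the boundary.

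\begin{theorem}\label{T:main}
We have $\sigma\in(0,\infty)$. For every starting point in $\CC$, the process $B^{(n)}$ converges in law to
\[
t\mapsto g\bigl(\fold(\sigma B_t)\bigr),
\]
where $g$ is uniform on $\GG$ and independent of $B$.
\end{theorem}

The walk is recurrent and so it changes octants infinitely often. The theorem shows that, for fixed $0<s<t$, it is unlikely to do so between times $sn^2$ and $tn^2$. The same method gives:

\begin{theorem}\label{T:random}
For $\PP$-a.e.\ $\omega$ and every starting point in $\CC(\omega)$, the simple random walk on $\CC(\omega)$, scaled as in \eqref{E:scaled}, converges in law to $\sigma B$.
\end{theorem}

The visible points are thus an exceptional configuration for the Quenched Invariance Principle of their own local limit.

\section{Connections and proof ideas}

We first review related work and then explain the main steps of the proof.

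\subsection{Earlier work}
The relevant results fall into three groups.

\smallskip\noindent
\textsl{(1) Geometry of the visible points.} Herzog and Stewart~\cite{HS} characterized the finite patterns that occur in $V$; these include arbitrarily large holes. Vardi~\cite{V} studied $\CC$ as a deterministic percolation cluster. The idea of building grids in $V$ out of rows and columns indexed by primes and almost primes is his. Pleasants and Huck~\cite{PH} and Martineau~\cite{M} identified the local limit of $V$, and Le Fourn, Liu and Martineau~\cite{LLM} studied its infinite components. The walks considered in \cite{CFF,S} are not walks on this graph. To our knowledge no scaling limit was known for the walk on $\CC$ or on $\CC(\omega)$.

\smallskip\noindent
\textsl{(2) Walks on random clusters.} The Quenched Invariance Principle for Bernoulli percolation is due to \cite{SS,BB,MP}, and reflected limits in orthants appear in \cite{CCK}. Extensions to dependent models \cite{PRS,DNS,GMS} assume decoupling inequalities, isoperimetric bounds or moment bounds on the faces. All of these results concern almost every sample of a law.

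\smallskip\noindent
\textsl{(3) De-randomized homogenization.} We take three ideas from Biskup~\cite{B}. The first is to attach an ergodic law to the given configuration through block averages. The second is a Conversion lemma, which dominates time averages along the walk by averages in space. The third is to use only bounded approximate correctors on the given configuration, and to bound Dirichlet energies from below through the empirical law of the gradient field.

\subsection{Key obstacles}
The theorem of \cite{B} requires positive conductances with bounded averages of a negative power. That assumption yields heat-kernel bounds, and it ensures that sets of zero density are harmless. Both consequences are lost when edges are missing, as the four lines above show. We must rule out further barriers at every scale, as well as traps near the starting point.

The natural tool is a supply of long rows and columns contained in $V$. A row of length $r$ at height $m$ can lie in $V$ only if $m$ has no prime factor below $r$. Such rows have density at most of order $1/\log r$. No single family of them can therefore carry a current of the right order of magnitude.

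\subsection{Proof outline}
We use all scales at once. At scales $r\le N^{0.17}$, a sieve argument shows that all but a fraction $r^{-1/20}$ of the squares of side $r$ in $[0,N]^2$ are crossed by at least $r/(\log r)^2$ visible rows and columns, up to a constant. At each place we use the smallest scale from which on this holds. The logarithmic loss is then incurred only on a polynomially small set. The remaining squares are crossed along rows and columns with prime index. This gives a family of paths whose load on the edges has bounded moments (Proposition~\ref{P:paths}). It is our substitute for the moment conditions of \cite{B}.

The paths are used twice. Together with the maximum principle and planarity, in the spirit of \cite{BB}, they bound the Green function and so give the Conversion lemma. They also identify the mean of a limiting gradient field, which yields homogenization of the Dirichlet energy in each octant. The latter gives the scaling limit from spread-out initial laws, and the Conversion lemma transfers it to a fixed starting point.

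\subsection{Organization}
Section~\ref{S:prelim} contains the arithmetic estimates and the convergence of block averages. Section~\ref{S:paths} constructs the paths and proves the Conversion lemma. Section~\ref{S:hom} treats the Dirichlet energy. The theorems are proved in Section~\ref{S:proof}, and Section~\ref{S:open} lists open problems.

\section{Preliminaries}\label{S:prelim}

Here we find long visible segments and relate $\CC$ to $\CC(\omega)$. Throughout, $c$ and $C$ are positive constants whose values may change, and distances between sites are taken in the norm $|\cdot|_\infty$.

\subsection{Input from number theory}
Call a positive integer \emph{$z$-rough} if it has no prime factor less than $z$, and write $e(t):=\mathrm e^{2\pi\mathrm it}$. We use three classical results.

\smallskip\noindent
(N1) \textsl{Linear sieve} \cite[Chapters 11--12]{FI}. For all large $z$ and $D:=z^{5/2}$, there are reals $(\lambda_d)_{d\le D}$ with $|\lambda_d|\le1$ such that
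\[
\sum_{d\mid m}\lambda_d\le1_{\{m\text{ is $z$-rough}\}}\quad(m\ge1)
\qquad\text{and}\qquad
\sum_{d\le D}\frac{\lambda_d}d\ge\frac c{\log z}.
\]

\noindent
(N2) \textsl{Large sieve} \cite{Mo}. If $\alpha$ runs over the reduced fractions in $[0,1)$ with denominator at most $D$, then for all complex $c_\alpha$,
\[
\sum_{y=1}^N\Bigl|\sum_\alpha c_\alpha e(\alpha y)\Bigr|^2\le(N+D^2)\sum_\alpha|c_\alpha|^2 .
\]

\noindent
(N3) \textsl{Primes in almost all short intervals}, a consequence of Huxley's density theorem \cite{Hu}; see \cite[Chapter 9]{Ha}. Fix $\epsilon>0$ and let $N^{1/6+\epsilon}\le\ell\le N$. For all but $o(N)$ integers $y\in[1,N]$, the interval $(y,y+\ell]$ contains at least $\ell/(2\log N)$ primes.

\subsection{Good squares}
A \emph{square of level $k\ge0$} is a set $S=(2^kz+[0,2^k)^2)\cap\Z^2$ with $z\in\Z^2$. Let $S^*$ be the union of $S$ and its eight neighbors of the same level. A \emph{road} of $S$ is a row or column of $S^*$ that meets $S$ and is contained in $V$. We call $S$ \emph{good} if it has at least $2^k/(k+1)^2$ roads in each of the two directions, and \emph{bad} otherwise. A \emph{node} of $S$ is the intersection point of a horizontal and a vertical road.

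Suppose that $S$ and $S'$ are good, and that $S'$ is either the parent of $S$ or a square of the same level sharing a side with $S$. Given nodes $\xi$ of $S$ and $\xi'$ of $S'$, follow the row of $\xi$ to the column of $\xi'$, and then that column to $\xi'$. This path lies in $V\cap S^*$. We call it a \emph{link}, and assign to it the level of $S$.

\begin{lemma}\label{L:bad}
If $r:=2^k\le N^{0.17}$, then at most $Cr^{-1/20}(N/r)^2$ bad squares of level $k$ meet $[0,N]^2$.
\end{lemma}

\begin{proof}
We may assume that $r$ is large. Put $z:=r^{1.1}$, $D:=z^{5/2}$ and $\ell:=r/2$, and note that $D^2\le N$. We first count rough numbers by a variance estimate, following the idea of Friedlander~\cite{F}. With $w_q:=\sum_{d\colon q\mid d}\lambda_d/d$ we have
\[
\sum_{d\mid m}\lambda_d=\sum_{q\le D}w_q\sum_{\substack{0\le b<q\\ \gcd(b,q)=1}}e(bm/q),
\qquad |w_q|\le\frac{1+\log D}q .
\]
Let $Z(y)$ be the sum of the left-hand side over $m\in(y,y+\ell]$. Parseval's identity modulo $q$ gives $\sum_{b=1}^{q-1}|\sum_{m=1}^\ell e(bm/q)|^2\le q\ell$. Hence (N2) implies
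\[
\sum_{y=1}^{2N}\bigl|Z(y)-\ell w_1\bigr|^2\le CN\ell(\log r)^3 .
\]
Put $\beta:=\ell w_1/2$, which is at least $cr/\log r$. If an interval $[jr,(j+1)r)$ with $j\ge1$ contains fewer than $\beta$ numbers that are $z$-rough, then $Z(y)<\beta$ for $r/2$ values of $y$ in it. By Chebyshev's inequality this happens for at most $C(N/r)(\log r)^5/r$ of the intervals that meet $[0,N]$.

Next call $x\in[1,2N]^2$ a \emph{defect} if its coordinates share a prime factor $p\ge z$. There are at most $\sum_{p\ge z}(2N/p)^2\le CN^2/z$ defects. So the number of squares $S$ for which $S^*$ contains more than $\beta/2$ defects is at most
\[
CN^2/(z\beta)\le C(N/r)^2r^{-0.1}\log r .
\]
Only $O(N/r)$ of the squares in question fail to have $S^*\subseteq[1,2N]^2$. In every square not excluded so far, at least $\beta/2$ rows and $\beta/2$ columns have a $z$-rough index and contain no defect in $S^*$. These are roads, and $\beta/2\ge r/(k+1)^2$.
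\end{proof}

Now fix a large $N$ and set $k_N:=\lfloor0.17\log_2N\rfloor$ and $r_N:=2^{k_N}$. Squares of level $k_N$ are \emph{top squares}. From here on a top square $S$ is also declared bad if $S^*\not\subseteq W$. For a site $x$, let
\[
h(x):=1+\max\bigl\{j\le k_N\colon\text{a bad square of level $j$ is within distance $2^{j+4}$ of }x\bigr\},
\]
with $h(x):=0$ if there is no such $j$. For fixed $M$, let $A_{k,M}$ be the set of sites in $W\cap\Lambda_{2N}$ that lie within distance $M2^j$ of a bad square of level $j$, for some $j\in[k,k_N]$. Only $O(N/r_N)$ top squares meet the vicinity of $\partial W$ in $\Lambda_{2N}$, so Lemma~\ref{L:bad} gives
\begin{equation}\label{E:tail}
|A_{k,M}|\le C_M2^{-k/20}N^2 .
\end{equation}
In particular, this bounds the number of sites in $W\cap\Lambda_{2N}$ with $h(x)>k$.

An interval $[jr_N,(j+1)r_N)$ is \emph{rich} if it contains at least $r_N/(4\log N)$ primes. Since $0.17>1/6$, (N3) shows that all but $o(N/r_N)$ of these intervals in $[0,N]$ are rich. For a prime $p$, the column $\{(p,y)\colon1\le y<p\}$ lies in $\CC$. It is visible and it meets the row $x_2=1$.

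\begin{lemma}\label{L:local}
Let $x\in W\cap\Lambda_N$ have $x_1$ in a rich interval and $h(x)\le k\le k_N$. Let $S$ be the square of level $k$ containing $x$. Then $x\in\CC$ if and only if $x$ is joined to the nodes of $S$ by a path in $V\cap S^*$.
\end{lemma}

\begin{proof}
The square $S$, its neighbors, and its ancestors up to the top level are good. Links join the nodes of $S$ to those of its top square, whose horizontal roads meet a prime column. So the nodes of $S$ lie in $\CC$. For the converse, take a horizontal road in each of the squares above and below $S$, and a vertical road in each of the squares to its left and right. These form a circuit around $S$ in $V\cap S^*$ that meets the roads of $S$. Any infinite path from $x$ must hit this circuit.
\end{proof}

\subsection{Stochastic framework}
For $\omega\in\Omega$ we define squares of level $k$ by shifting the above grid by $-\omega$ modulo $2^k$. Roads, good squares and the function $h_\omega$ are then defined from $V(\omega)$, with no top level and no reference to $W$. All of these objects are stationary.

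\begin{proposition}\label{P:avg}
We have $\PP(h_\omega(0)>k)\le C2^{-k/20}$, and $V(\omega)$ a.s.\ has a unique infinite component. Moreover, let $\phi$ be a continuous probability density with compact support in $W\cap(0,A)^2$, where $A$ is an integer, and put $N:=An$. If $x\in\Z^2$ is chosen with probability proportional to $\phi(x/n)$, then
\begin{equation}\label{E:avg}
\bigl(x,\,V-x,\,\CC-x,\,h(x+\cdot)\bigr)\ \underset{n\to\infty}{\overset{\rm law}\longrightarrow}\ \bigl(\omega,\,V(\omega),\,\CC(\omega),\,h_\omega\bigr)
\end{equation}
in the product topology, with $x$ regarded as an element of $\Omega$.
\end{proposition}

\begin{proof}
The point $x$ is asymptotically uniform modulo every integer. If only primes below $z$ are used in the definitions of $V$ and $V(\omega)$, both become periodic. This alters the state of a given site with probability at most $C/z$ in either setting, with a constant depending on $\phi$. So the first two coordinates in \eqref{E:avg} converge. Applying this for one fixed $\phi$, Lemma~\ref{L:bad} yields the bound on $h_\omega(0)$.

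Consequently, a.s.\ the squares containing the origin and their neighbors are good at all large levels. These squares a.s.\ exhaust $\Z^2$. Links join their roads into an infinite component, and the circuits from the proof of Lemma~\ref{L:local} show that there is no other. The criterion of that lemma also holds for $\CC(\omega)$.

Outside an event of probability $C2^{-k/20}+o(1)$, the values of $h$ and $1_\CC$ at a given site are thus determined by $V$ within distance $C2^k$ and by the residue of the site modulo $2^k$. The rule is the same in the random model. Taking $n\to\infty$ and then $k\to\infty$ gives \eqref{E:avg}.
\end{proof}

\section{Paths and the Conversion lemma}\label{S:paths}

In this section we route lattice lines through $\CC$ and deduce bounds on the walk. Write
\[
\EE(u,v):=\sum_{\{x,y\}\text{ edge of }\CC}\bigl(u(y)-u(x)\bigr)\bigl(v(y)-v(x)\bigr),
\]
$\EE(u):=\EE(u,u)$, and $\EE_A(u)$ for the same sum restricted to a set $A$ of edges.

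\subsection{Paths with bounded load}
Let $R_2$ be the set of sites $x$ such that $x_1$ lies in a rich interval $I\subseteq[r_N,N]$ and $1\le x_2\le\max I$.

Prime rows are not visible throughout $W$, so the horizontal direction needs more care. Call a closed rectangle $Q\subseteq W$ with non-empty interior \emph{clear} if it misses all the lines $x_1=jx_2$ with $j\in\mathbb N$. Given a clear $Q\subseteq(0,1)^2$, let $R_1$ be the set of sites in $NQ$ with $x_2$ in a rich interval. A point $(x_1,p)$ is invisible only if $p\mid x_1$. So, for $N$ large, the prime rows are visible in the $4r_N$-neighborhood of $NQ$. They meet prime columns there and hence lie in $\CC$.

\begin{proposition}\label{P:paths}
Let $N$ be large and $i\in\{1,2\}$. There are random points $\xi_i(x)\in\CC$ for $x\in R_i$, and random paths $\gamma_i(x)$ in $\CC\cap W$ from $\xi_i(x)$ to $\xi_i(x+e_i)$ for $x,x+e_i\in R_i$, such that:
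\begin{enumerate}
\item $\xi_i(x)$ and $\gamma_i(x)$ lie within distance $C2^{h(x)}$ of $x$;
\item $\xi_1(x)=\xi_2(x)$ if $x\in R_1\cap R_2$ and $h(x)\le k_N$;
\item for each edge $e$, the expected total number of traversals of $e$ by all the paths $\gamma_i(x)$ is at most $m(e):=C(1+h(e))^3$, where $h(e)$ is the larger of the values of $h$ at the ends of $e$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose independently a uniform node $\xi_S$ in every good square $S$ and a uniform prime $p_I$ in every rich interval $I$.

Suppose that the top square of $x$ is good. Let $S(x)$ be the largest square of level at most $k_N$ that contains $x$ and has a bad child, and let $S(x):=\{x\}$ if there is none. Then $S(x)$ and its ancestors up to the top level are good, and any two squares of the form $S(x)$ are equal or disjoint. Put $\xi_i(x):=\xi_{S(x)}$. This point lies in $\CC$ because the roads of the top square meet a prime line. If the top square of $x$ is bad, put
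\[
\xi_2(x):=\bigl(p_I,\min\{x_2,p_I-1\}\bigr)\ \text{ for }I\ni x_1,
\qquad
\xi_1(x):=(x_1,p_I)\ \text{ for }I\ni x_2 .
\]
To define $\gamma_i(x)$, let $x':=x+e_i$ and distinguish three cases.

(a) The top squares of $x$ and $x'$ are both good. If $S(x)=S(x')$, the path is trivial. Otherwise let $k$ be the larger of their two levels. The squares of level $k$ containing $x$ and $x'$ are good and share a side. We go up by links from $S(x)$ to level $k$, cross by a link, and go down by links to $S(x')$.

(b) Both top squares are bad. The path is then one edge of the prime line, or is trivial.

(c) Exactly one of the top squares is good. From the point lying in that square we go up by links to its chosen node. We then follow the road perpendicular to $e_i$ until the prime line, and finish along that line.

In case (a) with $k\ge1$, a bad square of level $k-1$ lies within distance $2^k+1$ of $x$. Hence $h(x)\ge k$, and $h(e)\ge k$ for every edge $e$ of the path. In cases (b) and (c) we have $h=k_N+1$ at $x$ and along the path. Claims (1) and (2) follow.

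For (3), a link of level $j$ that starts in $S$ stays in $S^*$, and contains a given edge with probability at most $C(j+1)^22^{-j}$. It is used only when $S$ contains exactly one of $x$ and $x'$, which leaves $C2^j$ choices of $x$. So links of level $j$ contribute at most $C(j+1)^2$ to the load of $e$, and contribute only if $j\le h(e)$. The other pieces in (b) and (c) can involve $e$ for at most $Cr_N$ choices of $x$, each with probability at most $Ck_N^2/r_N$. They occur only when $h(e)=k_N+1$. Summing these contributions gives (3).
\end{proof}

By \eqref{E:tail}, the sum of $m(e)^4$ over the edges in $W\cap\Lambda_{2N}$ is at most $CN^2$. For any set $A$ of edges of $\CC$ in this region, H\"older's inequality then gives
\begin{equation}\label{E:load}
\sum_{e\in A}m(e)\,|\nabla u(e)|\le CN\Bigl(\frac{|A|}{N^2}\Bigr)^{1/4}\EE_A(u)^{1/2},
\end{equation}
where $\nabla u(e)$ is the increment of $u$ along $e$.

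\subsection{The Conversion lemma}
The bounds on the walk will all come from the following capacity estimate.

\begin{lemma}\label{L:cap}
Let $u\colon\CC\to\R$ vanish outside $\Lambda_n$. Suppose that $u\ge s\ge0$ on a path in $\CC$ from $O$ to $x\in\Lambda_n$. Then
\[
s^2\le C\log\bigl(2n/|x|_\infty\bigr)\,\EE(u).
\]
\end{lemma}

\begin{proof}
By symmetry we may assume $x\in\overline W$. For $t$ large, let $\EE_t$ be the energy of $u$ in $W\cap\{0.9t\le x_1\le1.4t\}$, and apply Proposition~\ref{P:paths} with $N:=\lceil2t\rceil$.

Choose $y_1$ uniformly from the union of the rich intervals contained in $[t,1.1t]$. This set has at least $ct$ elements. With $I$ the interval containing $y_1$, concatenate the paths $\gamma_2(y_1,y_2)$ over $1\le y_2<\max I$. Top squares next to $\partial W$ are bad, so the result runs from $(p_I,1)$ to $(p_I,p_I-1)$. It stays within $o(t)$ of the strip $t\le x_1\le1.1t$. By \eqref{E:load}, the expected total variation of $u$ along it is at most $C\EE_t^{1/2}$. Fix a realization $\Gamma_t$ obeying this bound. By planarity, $\Gamma_t$ meets every lattice path in $W$ that runs from its left to its right.

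The rectangle $[0.95t,1.3t]\times[0.7t,0.9t]$ is clear. The same argument applied to $\gamma_1$ gives a path $\Gamma'_t$ across it along which the variation of $u$ is at most $C\EE_t^{1/2}$. This path meets both $\Gamma_t$ and $\Gamma_{1.1t}$.

Suppose that $|x|_\infty$ is large. Let $t_j:=1.1^j|x|_\infty/2$ and let $J$ be the first index with $t_J>2n$. After its last visit to $O$, the given path runs inside $W$ from $(2,1)$ to $x$. So $\Gamma_{t_0}$ contains a point where $u\ge s$, while $u=0$ on $\Gamma_{t_J}$. The regions defining the $\EE_{t_j}$ have bounded overlap, and hence
\[
s\le C\sum_{j=0}^J\EE_{t_j}^{1/2}\le C\sqrt{(J+1)\,\EE(u)} .
\]
Since $J+1\le C\log(2n/|x|_\infty)$, this is the claim. For the finitely many remaining $x$, start from a fixed large $t_0$ and join $x$ to $\Gamma_{t_0}$ by a path of bounded length.
\end{proof}

Let $Y$ be the continuous-time version of $X$ with unit jump rate, $L$ its generator and $P^x$ its law from $x$. Let $T_n$ be its exit time from $\Lambda_n$.

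\begin{lemma}[Conversion lemma]\label{L:conv}
For all $x_0\in O$, $n\ge1$ and $f\colon\CC\to[0,\infty)$,
\[
E^{x_0}\int_0^{T_n}f(Y_t)\,dt\le C\sum_{x\in\CC\cap\Lambda_n}f(x)\log\bigl(2n/|x|_\infty\bigr).
\]
\end{lemma}

\begin{proof}
Let $G(x)$ be the expected time spent at $x$ before $T_n$, divided by $\deg(x)$. Then $\EE(G,v)=v(x_0)$ for every $v$ vanishing outside $\Lambda_n$. Fix $x$ with $s:=G(x)>0$. As $G$ is harmonic in $\Lambda_n\smallsetminus\{x_0\}$, the maximum principle gives a path from $x_0$ to $x$ on which $G\ge s$. The function $u:=\min\{G,s\}$ obeys $\EE(u)\le\EE(G,u)=s$. Lemma~\ref{L:cap} now gives $s\le C\log(2n/|x|_\infty)$.
\end{proof}

\subsection{Exit time estimate}
We also need to know that the walk does not leave a box too quickly.

\begin{lemma}\label{L:exit}
For all $x_0\in O$, $n\ge8$ and $\delta>0$, we have $P^{x_0}(T_n\le\delta n^2)\le C\sqrt\delta$.
\end{lemma}

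\begin{proof}
Let $\lambda:=1/(\delta n^2)$ and $v(x):=E^x\mathrm e^{-\lambda T_n}$, so that $Lv=\lambda v$ in $\Lambda_n$. For $\eta$ vanishing outside $\Lambda_n$, summation by parts gives
\[
\EE(\eta v)+\lambda\sum_x\deg(x)\eta(x)^2v(x)^2=\sum_{\{x,y\}\text{ edge of }\CC}v(x)v(y)\bigl(\eta(x)-\eta(y)\bigr)^2 .
\]
Take first a $(C/n)$-Lipschitz $\eta$ equal to one on $\Lambda_{3n/4}$. Since $v\le1$, we get $\sum_{x\in\CC\cap\Lambda_{3n/4}}v(x)^2\le C\delta n^2$. Take next such an $\eta$ equal to one on $\Lambda_{n/4}$ and zero outside $\Lambda_{n/2}$. This gives $\EE(\eta v)\le C\delta$.

As $Lv>0$ in $\Lambda_n$, there is a path from $x_0$ to the complement of $\Lambda_n$ along which $v$ increases. Apply Lemma~\ref{L:cap} to $\eta v$ and to this path, stopped at the boundary of $\Lambda_{n/4}$. We get $v(x_0)^2\le C\delta$, and the claim follows by Markov's inequality.
\end{proof}

\section{Homogenization of Dirichlet energy}\label{S:hom}

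This section shows that the semigroup of the walk converges to the Neumann heat semigroup on the union of the open octants,
\[
U:=\bigcup_{g\in\GG}gW .
\]

\subsection{Notation and statement}
We identify a function $u_n$ on $\Z^2$ or on $\CC$ with the step function $y\mapsto u_n(\lfloor ny\rfloor)$, and we put $\rho_n(y):=\deg(\lfloor ny\rfloor)$. By Proposition~\ref{P:avg} and symmetry, $\rho_n\to\theta$ weak-$*$ in $L^\infty(\R^2)$. Note that $\theta>0$.

We write $u_n\to u$ if the $u_n$ are uniformly bounded, $u\in L^2\cap L^\infty$, and $\int|u_n-u|^2\rho_n\to0$. We say that the convergence is \emph{local} if it holds on every bounded set. Let $\Delta$ be the Neumann Laplacian on $U$.

\begin{theorem}\label{T:semi}
If $f_n\to f$, then $\mathrm e^{tn^2L}f_n\to\mathrm e^{t\sigma^2\Delta/2}f$ for every $t>0$.
\end{theorem}

As in Mosco's theory \cite{Mos}, this reduces to two bounds on the energy.

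\begin{proposition}\label{P:gamma}
We have $a>0$. Moreover:
\begin{enumerate}
\item Let $u_n\colon\CC\to\R$ be uniformly bounded with $\sup_n\EE(u_n)<\infty$. Then every subsequence has a further subsequence that converges locally to some $u$ with $\nabla u\in L^2(U)$, and along it
\[
a\int_U|\nabla u|^2\le\liminf_{n\to\infty}\EE(u_n).
\]
\item For every $v$ in a dense subset of $H^1(U)$ and every $\epsilon>0$, there are $v_n\to v$ with $\limsup_n\EE(v_n)\le a\int_U|\nabla v|^2+\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:semi} from Proposition~\ref{P:gamma}]
The function $u_n:=(1-n^2L)^{-1}f_n$ minimizes
\[
J_n(u):=\EE(u)+\int(u^2-2f_nu)\rho_n .
\]
The $u_n$ are uniformly bounded, and so are $\int u_n^2\rho_n$ and $\EE(u_n)$. Pass to a subsequence that converges locally to some $u\in H^1(U)$, and let
\[
J(v):=a\int_U|\nabla v|^2+\theta\int(v^2-2fv).
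\]
We have $\int f_nu_n\rho_n\to\theta\int fu$ and $\liminf\int u_n^2\rho_n\ge\theta\int u^2$. The two parts of the proposition therefore give
\[
J(u)\le\liminf J_n(u_n)\le\limsup J_n(u_n)\le\inf J .
\]
Hence $u=(1-\sigma^2\Delta/2)^{-1}f$ and $\int u_n^2\rho_n\to\theta\int u^2$. This implies $u_n\to u$ along the full sequence.

By iteration, the same holds for polynomials in the resolvent. The function $s\mapsto\mathrm e^{-ts}$ is a uniform limit on $[0,\infty)$ of polynomials in $(1+s)^{-1}$, so the Spectral Theorem finishes the proof.
\end{proof}

\subsection{Stationary fields}
A \emph{field} is a pair $F=(F_1,F_2)$ of functions in $L^2(\PP)$ such that $F_i$ vanishes unless $0,e_i\in\CC(\omega)$. It assigns the value $F_i(\tau_x\omega)$ to the oriented edge $(x,x+e_i)$, and the opposite value to the reversed edge. Put $\|F\|^2:=\E(F_1^2+F_2^2)$. A field is \emph{closed} if its sum around every cycle in $\CC(\omega)$ a.s.\ vanishes.

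For $p\in\R^2$ and periodic $\varphi$, let $\bar p$ and $\nabla\varphi$ be the closed fields whose components on the edges of $\CC(\omega)$ are $p_i$ and $\varphi\circ\tau_{e_i}-\varphi$. Let $\mathcal H$ be the closure of the set of all $\nabla\varphi$. The squared distance from $\bar p$ to $\mathcal H$ is a $\GG$-invariant quadratic form in $p$, so
\begin{equation}\label{E:dist}
\operatorname{dist}(\bar p,\mathcal H)^2=a|p|^2 .
\end{equation}

The construction of Proposition~\ref{P:paths} applies to $V(\omega)$ on all of $\Z^2$, with no top level. Only case (a) occurs. It gives stationary points $\xi(x)\in\CC(\omega)$ and paths $\gamma_i(x)$, whose load is at most $C(1+h_\omega)^3$. For a closed field $F$, let $M_i(F)$ be the expected sum of $F$ along $\gamma_i(0)$. Stationarity and the tail bound on $h_\omega$ show that this sum is absolutely integrable and
\begin{equation}\label{E:M}
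|M(F)|\le C\|F\| .
\end{equation}

An integrable function of the form $b\circ\tau_{e_i}-b$ has mean zero, as is seen by truncating $b$. Apply this with $b$ the average of $\varphi\circ\tau_{\xi(0)}$, or of $p\cdot\xi(0)$, over the choice of nodes. We get $M(\nabla\varphi)=0$ and $M(\bar p)=p$. Together with \eqref{E:dist} and \eqref{E:M}, this proves that $a>0$.

\begin{lemma}\label{L:field}
Every closed field obeys $\|F\|^2\ge a|M(F)|^2$.
\end{lemma}

\begin{proof}
Put $p:=M(F)$. By \eqref{E:dist}, it suffices to show that $F-\bar p\in\mathcal H$. Let $H$ be the component of $F-\bar p$ orthogonal to $\mathcal H$. It is closed and $M(H)=0$. Since periodic functions are dense in $L^2(\PP)$, it is the gradient of a harmonic function $\psi$ on $\CC(\omega)$. We will show that $H=0$.

Let $\tilde\psi(x)$ be the average of $\psi(\xi(x))$ over the choice of nodes, and normalize $\psi$ so that $\tilde\psi(0)=0$. The increments of $\tilde\psi$ are stationary, integrable and centered. By the ergodic theorem, $\tilde\psi(\pm ne_i)/n$ converges in $L^1$. A shift by $e_j$ changes $\tilde\psi(\pm ne_i)$ by a term bounded in $L^1$. So the limit is invariant under all shifts, and hence is zero. It follows that $\E|\tilde\psi(x)|=o(n)$ uniformly in $x\in\Lambda_{2n}$. The law of $(\psi-\tilde\psi)(x)1_{\{x\in\CC(\omega)\}}$ does not depend on $x$, and therefore
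\begin{equation}\label{E:sub}
\max_{x\in\Lambda_{2n}}\PP\bigl(x\in\CC(\omega),\ |\psi(x)|>\epsilon n\bigr)\underset{n\to\infty}\longrightarrow0,\qquad\epsilon>0 .
\end{equation}

We conclude with a truncated test function, a device known from the homogenization of singular structures; cf.\ \cite{ZP}. Let $\psi'$ be $\psi$ truncated at $\pm\epsilon n$. Let $\eta\ge0$ be $(1/n)$-Lipschitz, equal to one on $\Lambda_n$ and zero outside $\Lambda_{2n}$. Harmonicity gives $\sum_e\nabla\psi(e)\nabla(\eta\psi')(e)=0$. Since $\nabla\psi\,\nabla\psi'\ge0$ on each edge, the product rule yields
\[
\sum_{e\subseteq\Lambda_n}\nabla\psi(e)\nabla\psi'(e)\le\epsilon\sum_{e\subseteq\Lambda_{2n+1}}|\nabla\psi(e)| .
\]
Take expectations, divide by $n^2$ and let $n\to\infty$. By \eqref{E:sub}, we get $\|H\|^2\le C\epsilon\|H\|$. As $\epsilon$ is arbitrary, $H=0$.
\end{proof}

\subsection{Bounds on the energy}
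We begin with the upper bound, which is easier.

\begin{proof}[Proof of Proposition~\ref{P:gamma}(2)]
Consider the functions $v$ that are smooth up to the boundary in each octant, have bounded support, and vanish near the origin. They are dense in $H^1(U)$, since a point has zero capacity in the plane. Given periodic $\varphi_1,\varphi_2$, put
\[
v_n(x):=v(x/n)+\frac1n\sum_{i=1,2}\partial_iv(x/n)\,\varphi_i(x),\qquad x\in\CC .
\]
Every edge of $\CC$ that does not touch $O$ lies within one open octant. Taylor's formula and Proposition~\ref{P:avg} thus give
\[
\EE(v_n)\longrightarrow\int_U\Bigl\|\sum_{i=1,2}\partial_iv(y)\,(\bar e_i+\nabla\varphi_i)\Bigr\|^2dy .
\]
Now let $-\nabla\varphi_i$ approach the projection of $\bar e_i$ onto $\mathcal H$, and use \eqref{E:dist}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:gamma}(1)]
By symmetry it suffices to work in $W$. Given a compact subset of $W$, choose an integer $A$ so that it lies in $(0,A)^2$, and put $N:=An$. Constants may now depend on $A$ and on the bounds assumed on $u_n$. Let $u^i_n(x)$ be the expectation of $u_n(\xi_i(x))$ for $x\in R_i$, and zero otherwise. Here $R_1$ is taken for a clear rectangle that contains the one under consideration in its interior.

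\smallskip\noindent
\textsl{Step 1: Compactness.} Let $Q$ be a clear rectangle. Proposition~\ref{P:paths} and \eqref{E:load} give
\[
\sum_{x\in nQ}\bigl|u_n^i(x+e_i)-u_n^i(x)\bigr|\le Cn,\qquad i=1,2 .
\]
The bounded functions $u_n^1$ and $u_n^2$ agree at all but $o(n^2)$ sites of $nQ$. By the Kolmogorov--Riesz criterion, they converge in $L^2(Q)$ along a subsequence to a common limit $u$.

Suppose that $x\in\CC\cap R_2$ and $h(x)\le k\le k_N$. By Lemma~\ref{L:local}, $x$ is joined to $\xi_2(x)$ within distance $C2^k$. The sum of $|u_n(x)-u_n^2(x)|^2$ over all such $x$ is therefore at most $C_k\EE(u_n)$. The remaining sites of $\CC\cap nQ$ number at most $(C2^{-k/20}+o(1))n^2$. Hence $\int_Q|u_n-u|^2\rho_n\to0$.

Since $\theta>0$, this property determines $u$ regardless of the choice of $A$. Countably many clear rectangles cover $W$ up to a null set, so a diagonal argument gives local convergence. We may also assume that the measures $\sum_e|\nabla u_n(e)|^2\delta_{e/n}$ converge vaguely to a measure $\mu$, whose total mass is at most $\liminf\EE(u_n)$.

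\smallskip\noindent
\textsl{Step 2: The limiting field.} Let $\phi$ be a smooth probability density supported in the interior of a clear rectangle, and choose $x$ as in Proposition~\ref{P:avg}. Adjoin to the variables in \eqref{E:avg} the values of $n\nabla u_n$ on the edges of $\CC$, as seen from $x$. Each of these values is bounded in $L^2$, so the joint laws are tight.

A subsequential limit consists of $\omega$ and a jointly stationary function on the edges of $\CC(\omega)$ whose sums around cycles vanish. Let $F$ be the conditional expectation of this function given $\omega$. Then $F$ is a closed field. By Fatou's lemma and Jensen's inequality,
\begin{equation}\label{E:Fbound}
\|F\|^2\le\int\phi\,d\mu .
\end{equation}

We claim that $M_i(F)=-\int u\,\partial_i\phi$. Summation by parts shows that the right-hand side is the limit of
\begin{equation}\label{E:mean}
\frac1n\sum_x\phi(x/n)\bigl[u_n^i(x+e_i)-u_n^i(x)\bigr].
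\end{equation}
Fix $k$, and consider first the terms with $x\in R_i$ and $h(x)\le k$. For these, $n[u_n^i(x+e_i)-u_n^i(x)]$ is a linear combination of the values of $n\nabla u_n$ within distance $C2^k$ of $x$. Its coefficients are bounded, and are determined by $V$ near $x$ and by $x$ modulo $2^k$. They are given by the same rule as in the random model. The $L^2$ bound provides uniform integrability, and the sites outside $R_i$ have vanishing density. So this part of \eqref{E:mean} converges to the contribution of the event $\{h_\omega(0)\le k\}$ to $M_i(F)$.

By \eqref{E:tail} and Proposition~\ref{P:paths}(1), the paths $\gamma_i(x)$ with $h(x)>k$ use at most $C2^{-k/20}n^2$ edges. By \eqref{E:load}, their contribution to \eqref{E:mean} is at most $C2^{-k/80}$. Letting $k\to\infty$ proves the claim.

Lemma~\ref{L:field} and \eqref{E:Fbound} now give
\[
a\Bigl|\int u\,\nabla\phi\Bigr|^2\le\int\phi\,d\mu .
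\]
Apply this to the translates of a mollifier, integrate over the translation, and let the mollifier shrink. Writing $W'$ for $W$ with the lines $x_1=jx_2$ removed, we obtain $\nabla u\in L^2(W')$ and $a\int_{W'}|\nabla u|^2\le\mu(W)$.

\smallskip\noindent
\textsl{Step 3: The removed lines.} It remains to show that $u$ does not jump across a line $x_1=jx_2$ with $j\ge2$. The function $u_n^2$ is also defined near such a line. It is bounded, and it converges to $u$ on clear rectangles by Step 1. So it converges to $u$ in $L^1$ on the given compact subset of $W$. For a test function $\phi$ supported there, \eqref{E:load} gives
\[
\Bigl|\int u\,\partial_2\phi\Bigr|\le C\|\phi\|_\infty\,|\operatorname{supp}\phi|^{1/4}.
\]
Thus the distribution $\partial_2u$ is a measure that does not charge the line. As the line is not vertical, the traces of $u$ from its two sides agree. Hence $\nabla u\in L^2(W)$, and summing over the eight octants finishes the proof.
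\end{proof}

\section{Proof of the Invariance Principle}\label{S:proof}

We first treat initial laws that are spread out on the diffusive scale, and then pass to a fixed starting point. Put $Y^{(n)}_t:=Y_{n^2t}/n$. Its convergence is understood in the Skorohod space.

\subsection{Spread-out initial laws}

\begin{proposition}\label{P:spread}
Fix $K\ge1$. Suppose that, for each $n$, the law of $Y_0$ is supported in $\Lambda_{Kn}$ and gives mass at most $Kn^{-2}$ to each site. If $Y_0/n$ converges in law to $\nu$, then $Y^{(n)}$ converges in law to the Brownian motion with variance $\sigma^2$ that starts from $\nu$ and is reflected in the octant of its starting point.
\end{proposition}

\begin{proof}
For $M\ge2K$, let $Y'$ be the walk with its jumps out of $\Lambda_{Mn}$ suppressed. Start it from the normalized degree measure on $\CC\cap\Lambda_{Mn}$, which makes it stationary and reversible. By the decomposition of Lyons and Zheng~\cite{LZ}, its increments are half the difference of the increments of a forward and a backward martingale. Both martingales have bounded jumps occurring at a bounded rate. The Burkholder--Davis--Gundy inequality gives
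\begin{equation}\label{E:LZ}
E\sup_{s\le t}|Y'_{r+s}-Y'_r|^4\le Ct^2,\qquad r\ge0,\ t\ge1 .
\end{equation}
The initial law of $Y$ is at most $CKM^2$ times that of $Y'$, and the two walks agree until they reach the boundary of $\Lambda_{Mn}$. So $Y$ reaches this boundary by time $Tn^2$ with probability at most $CKT^2M^{-2}$. For fixed $M$, the bound \eqref{E:LZ} also controls the modulus of continuity. Hence $Y^{(n)}$ is tight and its limit points are continuous.

Now let $0<t_1<\dots<t_k$ and $f_1,\dots,f_k\in C_c(\R^2)$. By the Markov property and repeated use of Theorem~\ref{T:semi}, the functions
\[
x\mapsto E^x\prod_{j=1}^kf_j\bigl(Y^{(n)}_{t_j}\bigr)
\]
converge, in the sense of Section~\ref{S:hom}, to their counterpart for the reflected Brownian motion. The initial laws have bounded densities with respect to $\rho_n$, and these densities converge weak-$*$ when viewed as densities with respect to Lebesgue measure. Integrating against them identifies the finite-dimensional distributions of the limit.
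\end{proof}

\subsection{A fixed starting point}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We have shown that $a$ and $\theta$ are positive, and both are clearly finite. By the law of large numbers for the Poisson clock, it suffices to prove the convergence of $Y^{(n)}$.

The chain $Y$ is irreducible, and it is recurrent because $\CC$ is a subgraph of $\Z^2$. By Orey's theorem~\cite{O}, the laws of $Y_T$ from any two initial distributions approach each other in total variation as $T\to\infty$. A fixed initial stretch of time has no effect on the scaling limit. We may therefore take $Y_0$ uniform on $O$. The law of the whole path is then $\GG$-invariant.

Fix a small $\epsilon>0$, put $\delta:=\epsilon^4$, and let $\zeta$ be an independent uniform time in $[0,\delta n^2]$. Consider the event
\[
A_n:=\bigl\{\zeta<T_{\epsilon n},\ |Y_\zeta|_\infty>\epsilon^3n\bigr\}.
\]
Lemma~\ref{L:exit} gives $P(T_{\epsilon n}\le\delta n^2)\le C\epsilon$. The Conversion lemma gives
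\[
P\bigl(\zeta<T_{\epsilon n},\ Y_\zeta=x\bigr)\le\frac C{\delta n^2}\log\bigl(2\epsilon n/|x|_\infty\bigr),\qquad x\in\CC\cap\Lambda_{\epsilon n}.
\]
Summing this over $|x|_\infty\le\epsilon^3n$ shows that $P(A_n)\ge1-C\epsilon$ for $n$ large. The same bound shows that, conditionally on $A_n$, the law of $Y_\zeta$ satisfies the hypothesis of Proposition~\ref{P:spread} with $K$ depending on $\epsilon$. This law is also $\GG$-invariant.

Conditionally on $A_n$, the processes $t\mapsto Y_{\zeta+n^2t}/n$ are therefore tight. Each of their limit points has the form
\[
t\mapsto g\bigl(\fold(y+\sigma B_t)\bigr),
\]
where $y$, $g$ and $B$ are independent, $|y|_\infty\le\epsilon$, and $g$ is uniform on $\GG$. Since $\fold$ is $1$-Lipschitz, this process is uniformly within $\epsilon$ of the one in the theorem.

On $A_n$ the walk stays in $\Lambda_{\epsilon n}$ until time $\zeta\le\delta n^2$. So, on any compact time interval, $Y^{(n)}$ differs from the shifted process by at most $2\epsilon$ plus the oscillation of the latter over intervals of length $\delta$. Letting $n\to\infty$ and then $\epsilon\downarrow0$ proves the claim.
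\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:random}]
We use the stationary paths from Section~\ref{S:hom}, which are defined on all of $\Z^2$. Three facts hold for $\PP$-a.e.\ $\omega$.

First, the ergodic theorem gives the analogue of \eqref{E:avg} for every compactly supported $\phi$ on $\R^2$. Second, it gives \eqref{E:load} on $\Lambda_{2N}$ with a constant depending on $\omega$, and \eqref{E:tail} for each fixed $k$ and $M$ in the limit $N\to\infty$. Third, $\max_{x\in\Lambda_N}2^{h_\omega(x)}=o(N)$. Indeed, for each $\epsilon>0$ the maximum exceeds $\epsilon N$ with probability at most $C_\epsilon N^{-1/20}$, which is summable along powers of two.

Section~\ref{S:hom} now applies with $U:=\R^2$. Every rectangle may be treated as clear, and Step 3 is not needed.

In Lemma~\ref{L:cap}, replace $O$ by the starting vertex. For $\Gamma_t$, concatenate the paths along the boundary of $\Lambda_R$, with $R$ a uniform integer in $[t,1.1t]$. This closed path stays within $o(t)$ of that boundary and so surrounds $\Lambda_{0.9t}$. The paths $\Gamma'_t$ are constructed as before. The proofs of Lemmas~\ref{L:cap}--\ref{L:exit} then go through for $n$ large, with constants depending on $\omega$ and on the starting vertex, and with $|x|_\infty$ replaced by $\max\{1,|x|_\infty\}$.

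Proposition~\ref{P:spread} follows with an unreflected limit. The proof of Theorem~\ref{T:main} now applies from the given vertex, without the symmetrization. The limit points of the shifted process are of the form $y+\sigma B$ with $|y|_\infty\le\epsilon$, and letting $\epsilon\downarrow0$ finishes the proof.
\end{proof}

\section{Extensions and open problems}\label{S:open}

We end with three questions that our arguments do not settle.

\subsection{Higher dimensions}
In $\Z^d$ with $d\ge3$, the coordinate and diagonal hyperplanes contain a positive density of visible points and no longer act as walls. We expect:

\begin{conjecture}
For $d\ge3$, the simple random walk on the component of $e_1$ among the visible points of $\Z^d$ converges, under diffusive scaling, to a non-degenerate isotropic Brownian motion.
\end{conjecture}

Long visible lines are plentiful in these dimensions. What is missing is a replacement for Lemma~\ref{L:cap}, whose proof uses planarity.

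\subsection{Moving starting points}
Our estimates on bad squares are averages over boxes centered at the origin. They do not control the worst pocket of $\CC$ in a box.

\begin{problem}
Decide whether the reflected limit holds for every sequence of starting points $x_n\in\CC$ with $x_n/n$ converging to a point of $W$.
\end{problem}

\subsection{Other sieved sets}
The roads used here exist because a prime must divide both coordinates in order to remove a point. Other arithmetic sets, such as the square-free Gaussian integers, have ergodic local limits but no evident supply of long open segments.

\begin{problem}
Find conditions on a sieved subset of $\Z^2$ that imply an analogue of Proposition~\ref{P:paths}, and determine which curves, if any, reflect the limiting motion.
\end{problem}

\begin{thebibliography}{99}

\bibitem{BB} N.~Berger and M.~Biskup, Quenched invariance principle for simple random walk on percolation clusters, \emph{Probab. Theory Related Fields} 137 (2007), 83--120.

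\bibitem{B} M.~Biskup, Homogenization theory of random walks among deterministic conductances, arXiv preprint (2023).

\bibitem{CCK} Z.-Q.~Chen, D.~A.~Croydon and T.~Kumagai, Quenched invariance principles for random walks and elliptic diffusions in random media with boundary, \emph{Ann. Probab.} 43 (2015), 1594--1642.

\bibitem{CFF} J.~Cilleruelo, J.~L.~Fern\'andez and P.~Fern\'andez, Visible lattice points in random walks, arXiv:1512.04722.

\bibitem{DNS} J.-D.~Deuschel, T.~A.~Nguyen and M.~Slowik, Quenched invariance principles for the random conductance model on a random graph with degenerate ergodic weights, \emph{Probab. Theory Related Fields} 170 (2018), 363--386.

\bibitem{F} J.~B.~Friedlander, Sifting short intervals, \emph{Math. Proc. Cambridge Philos. Soc.} 91 (1982), 9--15.

\bibitem{FI} J.~Friedlander and H.~Iwaniec, \emph{Opera de Cribro}, American Mathematical Society, 2010.

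\bibitem{GMS} E.~Gwynne, J.~Miller and S.~Sheffield, An invariance principle for ergodic scale-free random environments, arXiv:1807.07515.

\bibitem{Ha} G.~Harman, \emph{Prime-Detecting Sieves}, Princeton University Press, 2007.

\bibitem{HS} F.~Herzog and B.~M.~Stewart, Patterns of visible and nonvisible lattice points, \emph{Amer. Math. Monthly} 78 (1971), 487--496.

\bibitem{Hu} M.~N.~Huxley, On the difference between consecutive primes, \emph{Invent. Math.} 15 (1972), 164--170.

\bibitem{LLM} S.~Le Fourn, M.~Liu and S.~Martineau, Percolative properties of the random coprime colouring, arXiv:2509.08452.

\bibitem{LZ} T.~J.~Lyons and W.~Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, \emph{Ast\'erisque} 157--158 (1988), 249--271.

\bibitem{M} S.~Martineau, On coprime percolation, the visibility graphon, and the local limit of the GCD profile, \emph{Electron. Commun. Probab.} 27 (2022).

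\bibitem{MP} P.~Mathieu and A.~Piatnitski, Quenched invariance principles for random walks on percolation clusters, \emph{Proc. R. Soc. A} 463 (2007), 2287--2307.

\bibitem{Mo} H.~L.~Montgomery, The analytic principle of the large sieve, \emph{Bull. Amer. Math. Soc.} 84 (1978), 547--567.

\bibitem{Mos} U.~Mosco, Composite media and asymptotic Dirichlet forms, \emph{J. Funct. Anal.} 123 (1994), 368--421.

\bibitem{O} S.~Orey, An ergodic theorem for Markov chains, \emph{Z. Wahrsch. Verw. Gebiete} 1 (1962), 174--176.

\bibitem{PH} P.~A.~B.~Pleasants and C.~Huck, Entropy and diffraction of the $k$-free points in $n$-dimensional lattices, \emph{Discrete Comput. Geom.} 50 (2013), 39--68.

\bibitem{PRS} E.~B.~Procaccia, R.~Rosenthal and A.~Sapozhnikov, Quenched invariance principle for simple random walk on clusters in correlated percolation models, \emph{Probab. Theory Related Fields} 166 (2016), 619--657.

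\bibitem{S} O.~Sargent, Random walks on primitive lattice points, arXiv:1711.00518.

\bibitem{SS} V.~Sidoravicius and A.-S.~Sznitman, Quenched invariance principles for walks on clusters of percolation or among random conductances, \emph{Probab. Theory Related Fields} 129 (2004), 219--244.

\bibitem{V} I.~Vardi, Deterministic percolation, \emph{Comm. Math. Phys.} 207 (1999), 43--66.

\bibitem{ZP} V.~V.~Zhikov and A.~L.~Pyatnitskii, Homogenization of random singular structures and random measures, \emph{Izv. Math.} 70 (2006), 19--67.

\end{thebibliography}

\end{document}
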